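# Topological rigidity of non-invertible Anosov maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for a $C^1$-open and $C^\infty$-dense set of transitive, non-invertible, non-expanding Anosov maps of any closed manifold, every topological conjugacy to another smooth Anosov map is a $C^\infty$ diffeomorphism. For toral maps we remove all assumptions on the stable dimension, on the spectrum and on closeness to the linear model from the rigidity theorem of An, Gan, Gu and Shi. The same argument shows that a toral Anosov diffeomorphism with irreducible linearization and constant periodic Lyapunov exponents is $C^{1+\beta}$ conjugate to a linear one.

## 1. Introduction

An *Anosov map* of a closed connected manifold $M$ is a local diffeomorphism $f$ with a continuous invariant subbundle $E^s$ that is uniformly contracted, while $TM/E^s$ is uniformly expanded. We always assume $E^s\ne0$. Each past $\hat x=(x,x_{-1},x_{-2},\dots)$ of a point $x$ determines an *unstable space* $E^u(\hat x)$ complementary to $E^s_x$. The map is *special* if this space depends only on $x$.

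Mañé and Pugh [MP] and Przytycki [P] showed that such maps are never structurally stable when they are non-invertible. The basic problem is therefore to decide how much of the smooth structure a topological conjugacy remembers.

### Previous results

Call an integer matrix *irreducible* if its characteristic polynomial is irreducible over $\mathbb Q$. Call it *totally non-invertible* if no eigenvalue is an algebraic unit. An irreducible matrix with $|\det|>1$ is totally non-invertible.

* An, Gan, Gu and Shi [AGGS] studied non-invertible Anosov maps of $\mathbb T^d$ with irreducible linearization $A$. They proved that $f$ is special if and only if its stable periodic exponents are constant, and that the conjugacy to $A$ is then smooth along stable leaves. They assume either that $\dim E^s=1$, or that $f$ is $C^1$-close to $A$ and the stable spectrum of $A$ is real and simple.
* Gu and Shi [GS] proved smoothness along stable leaves for conjugacies between two nonlinear irreducible maps with $\dim E^s=1$. On $\mathbb T^2$ they obtained a smooth conjugacy under the extra hypothesis that the periodic Jacobians match. Cantarino and Varão [CV] asked for conjugate non-special maps of $\mathbb T^2$ whose conjugacy is not $C^1$.
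* There are extensions to nilmanifolds with $\dim E^s=1$ [GL] and to derived-from-Anosov maps of $\mathbb T^2$ [GX]. Kalinin and Sadovskaya [KS1] treat the analogous problem for strong foliations of diffeomorphisms.
* For diffeomorphisms, following [G, DG, KS2] and other work, Wang [W] proved that a $C^2$ toral Anosov diffeomorphism with irreducible linearization $A$ is $C^{1+\beta}$ conjugate to $A$ if $Df^n_p$ is conjugate to $A^n$ whenever $f^np=p$.

### New results

A point $x$ is *nondegenerate* if, for every $v\in T_xM\setminus E^s_x$, the points where the unstable spaces at $x$ meet $v+E^s_x$ affinely span $v+E^s_x$. The map is *nondegenerate* if it has at least one such point.

**Theorem A.** *Let $M$ be any closed connected manifold.*

1. *Let $f$ be a transitive nondegenerate $C^\infty$ Anosov map of $M$. Then every homeomorphism that conjugates $f$ to a $C^\infty$ Anosov map $g$ is a $C^\infty$ diffeomorphism.*
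2. *Nondegenerate maps are $C^1$-open and $C^\infty$-dense among the non-invertible $C^\infty$ Anosov maps of $M$ with $E^s\neq0$.*

So the topological and smooth classifications generically coincide. There is no hypothesis on periodic data, dimension, bunching or irreducibility, and no genericity hypothesis on $g$. Transitivity is automatic on tori and infra-nilmanifolds. On $\mathbb T^2$, nondegenerate means non-special, so the examples asked for in [CV] do not exist in the $C^\infty$ category.

The second theorem treats special maps. Let $f$ be an Anosov map of $\mathbb T^d$ with lift $F$ and linearization $A$, and let $\mathbb R^d=L^s\oplus L^u$ be the hyperbolic splitting of $A$. There is a unique homeomorphism $H$ of $\mathbb R^d$ with $HF=AH$ and $H-\mathrm{id}$ bounded, and $H^{\pm1}$ are uniformly continuous [AH, §§8.2, 8.4]. Let $H^s$ be the $L^s$-component of $H$. Consider the following conditions.

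* **(a)** $f$ is special. Equivalently, $f$ is topologically conjugate to $A$.
* **(b)** All periodic points have the same stable Lyapunov exponents, counted with multiplicity.
* **(c)** $H$ descends to $\mathbb T^d$, and $H^s$ is $C^{1+\beta}$ for some $\beta>0$ and maps each stable leaf diffeomorphically onto $L^s$.

Condition (c) clearly implies (a), and it implies (b) with the exponents of $A$.

**Theorem B.** *Let $f$ be any $C^{1+\alpha}$ Anosov map of $\mathbb T^d$.*

1. *If $A$ is totally non-invertible, then (a) implies (c). If in addition $f$ is $C^\infty$, then so is $H^s$.*
2. *If $A$ is irreducible, then (b) implies (c).*

In particular, (a), (b) and (c) are equivalent for every irreducible non-invertible Anosov map. The hypothesis on $A$ in part 1 is necessary, and irreducibility cannot be dropped from part 2 (Section 6).

Part 2 allows $f$ to be invertible. Applying it to $f$ and to $f^{-1}$ gives the following strengthening of [W].

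**Corollary C.** *Let $f$ be a $C^{1+\alpha}$ Anosov diffeomorphism of $\mathbb T^d$ with irreducible linearization $A$. If all periodic points of $f$ have the same Lyapunov exponents, then $f$ is $C^{1+\beta}$ conjugate to $A$.*

We do not treat conjugacies between maps that are neither special nor nondegenerate.

**Sources of the methods.** Proposition 3.1 is a version, for Hölder foliations, of the topological rigidity of smooth webs [DJ]. Lemma 2.1 uses Taylor polynomials in the spirit of Yomdin [Y]. Playing subexponential derivative growth against exponential convergence is an idea from [FKS]. Proposition 4.4 extends the extremal argument of [AGGS], with covering numbers in place of lengths. The induction over strong foliations in Section 5 goes back to [G], and [W] also starts from a conformal layer of a Lyapunov block.

## 2. Preliminaries

We use the following standard facts [MP, P, AH, KH, Pe].

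A lift $F$ of $f$ to the universal cover is an Anosov diffeomorphism, and the derivatives of $F^{\pm1}$ are bounded. So the classical theory applies with uniform constants. If $f$ is $C^{1+\alpha}$, the foliations $W^s,W^u$ of $F$ have Hölder tangent fields and absolutely continuous holonomies. If $f$ is $C^\infty$, their leaves are uniformly $C^\infty$.

The foliation $W^s$ descends to $M$. Each lift of a small ball $U\subset M$ gives an *unstable foliation* of $U$. The tangent spaces of these foliations at $x$ are dense among the unstable spaces at $x$.

The shift on the space $\hat M$ of pasts is a hyperbolic homeomorphism, and it is transitive if $f$ is. Local stable and unstable manifolds depend Hölder continuously, in $C^0$, on the point of $\hat M$. A topological conjugacy is bi-Hölder and preserves stable and unstable foliations.

We also use Journé's lemma [J]: a function that is uniformly $C^\infty$ along two transverse continuous foliations with uniformly $C^\infty$ leaves is $C^\infty$.

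The next lemma turns a uniform Hölder bound into subexponential bounds on all derivatives. Write $B_r$ for the ball of radius $r$ about $0$ in $\mathbb R^m$.

**Lemma 2.1.** *Let $\phi_1,\dots,\phi_n:B_1\to\mathbb R^m$ satisfy $\phi_j(0)=0$ and $\|\phi_j\|_{C^k}\le M_k$ for all $k$. Suppose that the maps $\Phi_j=\phi_j\circ\dots\circ\phi_1$ are defined on $B_\rho$ and satisfy $|\Phi_j(z)|\le K|z|^\beta$. Then for all $k$ and all $\varepsilon>0$,*
$$\|D^k\Phi_n(0)\|\le Ce^{\varepsilon n},$$
*where $C$ depends only on $k,\varepsilon,m,\rho,K,\beta$ and the sequence $(M_l)$.*

*Proof.* Let $\Lambda=2\max(M_1,1)$. By the chain rule and induction, a composition of $l$ of the maps has $q$-th derivative at most $C_q\Lambda^{ql}$ wherever it is defined. So we may assume that $n$ is large.

Put $r=e^{-\varepsilon n}$ and $R=Kr^\beta$, so that $\Phi_j(B_r)\subset B_R$ for all $j$. Fix an integer $b$ with $\Lambda^{1/b}\le e^{\varepsilon\beta/2}$. Cut the composition into $b$ blocks of length $l\le n/b+1$. Since $\Lambda^lR=O(e^{-\varepsilon\beta n/2})$, each block is defined on $B_{2R}$. On that ball it differs from its Taylor polynomial of degree $q-1$ at $0$ by at most
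$$\tau=C'_qe^{-q\varepsilon\beta n/2}.$$

Choose $q>k$, independent of $n$, such that $b\Lambda^n\tau<R$ for large $n$. Let $P$ be the composition of the $b$ Taylor polynomials. By induction over the blocks, the partial compositions of these polynomials map $B_r$ into $B_{2R}$ and differ there from the true partial compositions by at most $b\Lambda^n\tau$.

Thus $|P|\le2R$ on $B_r$. The degree of $P$ is at most $q^b$, which does not depend on $n$, and $P$ has the same $k$-jet at $0$ as $\Phi_n$. All norms on polynomials of bounded degree are equivalent, so $\|D^k\Phi_n(0)\|\le Cr^{-k}=Ce^{k\varepsilon n}$. Now replace $\varepsilon$ by $\varepsilon/k$. ∎

**Lemma 2.2.** *Suppose that maps $\varphi_n$ on a ball satisfy $\|\varphi_n-\varphi\|_{C^0}\le Ce^{-cn}$ for some $c>0$, and $\|\varphi_n\|_{C^k}\le C_{k,\varepsilon}e^{\varepsilon n}$ for all $k$ and all $\varepsilon>0$. Then $\varphi$ is $C^\infty$, with bounds depending only on these constants.*

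*Proof.* The interpolation inequality $\|u\|_{C^k}\le C\|u\|_{C^0}^{1/2}\|u\|_{C^{2k}}^{1/2}$ shows that $\sum\|\varphi_{n+1}-\varphi_n\|_{C^k}$ converges. ∎

## 3. Proof of Theorem A

### 3.1. Maps that preserve a web

Call a foliation *regular* if its leaves are uniformly $C^\infty$ and its tangent field is Hölder.

**Proposition 3.1.** *Let $h$ be a locally Hölder map between open subsets of $\mathbb R^d$. Suppose that it maps plaques of regular foliations $\mathcal F_0,\dots,\mathcal F_m$ into plaques of regular foliations $\mathcal F_0',\dots,\mathcal F_m'$. Suppose that the tangent fields satisfy, at every point,*
$$E_0+E_i=\mathbb R^d,\qquad E_0'\cap E_i'=0\qquad(1\le i\le m),$$
$$E_1+\dots+E_m=\mathbb R^d,\qquad E_1'\cap\dots\cap E_m'=0 .$$
*Then $h$ is $C^\infty$.*

*Proof.* Let $\alpha\le1$ be a Hölder exponent for all the tangent fields. Suppose that $h\in C^\beta_{\rm loc}$ with $\beta\notin\mathbb N$. Put $\beta_0=\min(\beta,1)$ and $\delta=\alpha\beta_0$. We show that $h\in C^{\beta'}_{\rm loc}$ for every $\beta'<\beta+\delta$. Iterating this proves the proposition.

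Fix an integer $n>\beta+\delta$, a point $x$ and a small $r$. All estimates are uniform for $x$ in a compact set. Write $u\approx0$ if $u=O(r^{\beta+\delta})$ on $B(x,Cr)$ for each fixed $C$. Let $\Delta_vu(z)=u(z+v)-u(z)$. Let $D_i$ stand for any product of $n$ operators $\Delta_v$ with $v\in E_i(x)$ and $|v|=O(r)$. Let $\pi_i$ be the orthogonal projection onto $E_i'(hx)^\perp$. We claim that
$$\pi_iD_ih\approx0\qquad(0\le i\le m).\tag{3.1}$$

Write $h=P+R$, where $P$ is the Taylor polynomial of $h$ at $x$ of degree $\lfloor\beta\rfloor$. On $B(x,Cr)$ we have
$$R=O(r^\beta),\qquad |R(y)-R(y')|=O\big(r^{\beta-\beta_0}|y-y'|^{\beta_0}\big).$$

Let $z\in B(x,Cr)$, and parametrize its $\mathcal F_i$-plaque as a graph $\gamma(t)$ over $t\in E_i(x)$, with $\gamma(0)=z$. For $|t|=O(r)$ we have $\gamma(t)=z+t+O(r^{1+\alpha})$. Hence
$$R(\gamma(t))=R(z+t)+O(r^{\beta+\delta}).$$

The $\mathcal F'_i$-plaque of $h(z)$ is a graph over $E_i'(hx)$. So it is the zero set of a map $\Phi$ with uniformly bounded derivatives, and $D\Phi=\pi_i+O(r^\delta)$ within distance $O(r^{\beta_0})$ of $h(x)$. Therefore
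$$0=\Phi(h\gamma(t))=\Phi(P\gamma(t))+\pi_iR(\gamma(t))+O(r^{\beta+\delta}).$$
Combining the last two displays gives
$$\pi_ih(z+t)=\pi_iP(z+t)-\Phi(P\gamma(t))+O(r^{\beta+\delta}).$$
The first two terms on the right have bounded $C^n$ norm in $t$, so their $n$-th differences are $O(r^n)$. This proves (3.1).

The relation $\approx0$ is preserved by shifts $S_v$ with $|v|=O(r)$, and $\Delta_{v+w}=\Delta_v+S_v\Delta_w$. Let $|v|\le r$. Decomposing $v$ and expanding, we obtain two facts.

* The operator $\Delta_v^{mn}$ is a sum of boundedly many terms, each containing a factor $D_i$ with $i\ge1$.
* For each $i\geq1$, the operator $\Delta_v^{2n}$ is a sum of boundedly many terms, each containing a factor $D_0$ or $D_i$.

Since $E_0'\cap E_i'=0$, (3.1) gives $D_0D_ih\approx0$ for $i\geq 1$. By the first fact, $D_0\Delta_v^{mn}h\approx0$. By the second fact and (3.1), $\pi_i\Delta_v^{(m+2)n}h\approx0$ for every $i\ge1$. Since $\bigcap_{i\ge1}E_i'=0$, we conclude that
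$$|\Delta_v^{(m+2)n}h(x)|\le C|v|^{\beta+\delta}.$$
The characterization of Hölder spaces by finite differences [T] gives $h\in C^{\beta'}_{\rm loc}$ for all $\beta'<\beta+\delta$. ∎

### 3.2. The unstable spaces of $g$ span

Let $hf=gh$ be as in Theorem A. Nondegeneracy at a point is witnessed by finitely many unstable foliations. By continuity there are an open set $U$ and unstable foliations $\mathcal F_1,\dots,\mathcal F_m$ of $U$ that witness it at every point of $U$. Put $\mathcal F_0=W^s$ and $\mathcal F_i'=h\mathcal F_i$. Let $s$ and $u$ be the stable and unstable dimensions.

**Lemma 3.2.** *For some $x\in U$, the tangent spaces of $\mathcal F_1',\dots,\mathcal F_m'$ span the tangent space at $h(x)$.*

*Proof.* **Choice of the point.** On the plaques of $\mathcal F_1$ and of $\mathcal F_0$, let $\nu^u$ and $\nu^s$ be the pullbacks under $h$ of leaf volume. Write $B^u$ and $B^s$ for balls in these plaques. Consider the conditions
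$$\limsup_{r\to0}r^{-u}\nu^u(B^u(x,r))<\infty,\qquad \liminf_{r\to0}r^{-s}\nu^s(B^s(x,r))>0.\tag{3.2}$$
By differentiation of measures, the first holds volume-almost everywhere on each $\mathcal F_1$-plaque, and the second holds $\nu^s$-almost everywhere on each stable plaque.

Take a product box $D^u\times D^s$ for these two foliations. Stable holonomies preserve null sets for volume, by absolute continuity for $f$. Holonomies along $\mathcal F_1$ preserve null sets for $\nu^s$, by absolute continuity for $g$. By Fubini's theorem, both conditions hold almost everywhere for $\mathrm{vol}\times\nu^s$. Fix a point $x$ satisfying (3.2).

Choose coordinates centred at $x$ in which $E_1(x)=\mathbb R^u\times0$ and $E_0(x)=0\times\mathbb R^s$. For $i\geq 1$, the space $E_i(x)$ is the graph of a linear map $G_i:\mathbb R^u\to\mathbb R^s$. Define $G_i'$ at $h(x)$ in the same way. We must show that $V=\sum_i\operatorname{im}G_i'$ is all of $\mathbb R^s$.

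**A path with a short image.** By (3.2) there is $K$ such that, for small $r$, the ball of radius $Kr$ about $h(x)$ in its $\mathcal F_1'$-plaque is not contained in $h(B^u(x,r))$. So there is a path $\zeta:[0,1]\to\overline{B^u(x,r)}$ from $x$ to the boundary such that $h\zeta$ stays within $Kr$ of $h(x)$. Let $b(\tau)$ and $b'(\tau)$ be the $\mathbb R^u$-coordinates of $\zeta(\tau)$ and $h\zeta(\tau)$. Both are $O(r)$, and $|b(1)|$ is comparable to $r$.

Define a local homeomorphism $\gamma_{i,\tau}$ of the stable plaque of $x$ as follows: slide along $\mathcal F_i$ to the stable plaque of $\zeta(\tau)$, then return along $\mathcal F_1$. It depends continuously on $\tau$, and $\gamma_{i,0}=\mathrm{id}$. All tangent fields are continuous. So at points $y$ and $y'$ within $O(r)$ of $x$ and $h(x)$ respectively,
$$\gamma_{i,\tau}^{\pm1}(y)=y\pm G_ib(\tau)+o(r),\qquad h\gamma_{i,\tau}^{\pm1}h^{-1}(y')=y'\pm G_i'b'(\tau)+o(r).\tag{3.3}$$

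**Filling a stable ball.** By nondegeneracy and compactness of the unit sphere, there are indices $i_1,\dots,i_s$ such that the matrix $e$ with columns $G_{i_j}b(1)/r$ has norm and inverse bounded independently of $r$. For $t=k+\tau$ with $k\in\mathbb Z$ and $\tau\in[0,1]$, put $\Gamma_{j,t}=\gamma_{i_j,\tau}\circ\gamma_{i_j,1}^k$. For fixed $N$ and small $r$, define the continuous map
$$\Theta(t_1,\dots,t_s)=\Gamma_{1,t_1}\circ\dots\circ\Gamma_{s,t_s}(x),\qquad t\in[-N,N]^s.$$

Identify the stable plaque with its projection to $\mathbb R^s$. By (3.3), for small $r$ the map $e^{-1}\Theta/r$ is within $C_1$ of the identity, where $C_1$ does not depend on $N$. By Brouwer's theorem, its image contains $[-N+C_1,N-C_1]^s$. So we can fix $N$ such that the image of $\Theta$ contains $B^s(x,r)$ for all small $r$.

By the second formula in (3.3), the image of $h\Theta$ lies within $O(r)$ of $h(x)$ and within $o(r)$ of $V$. If $V\ne\mathbb R^s$, then $\nu^s(B^s(x,r))=o(r^s)$. This contradicts (3.2). ∎

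### 3.3. Smoothness spreads

**Proposition 3.3.** *A conjugacy $h$ between transitive $C^\infty$ Anosov maps that is $C^\infty$ on a nonempty open set $U$ is $C^\infty$ everywhere.*

*Proof.* By Journé's lemma on the universal cover, it suffices to prove uniform smoothness along stable leaves and along unstable leaves. Let $T$ be the shift on $\hat M$ in the first case and its inverse in the second. Then $T$ contracts the leaves in question. Define $T_g$ in the same way for $g$. Fix nonempty open sets $U''\Subset U'\Subset U$.

Suppose that $T^n\hat y$ lies over $U'$. Near $\hat y$ in its leaf,
$$h=T_g^{-n}\circ h\circ T^n.$$
In uniform leaf charts centred along the orbits, this is a composition of $2n+1$ maps with uniformly bounded derivatives of every order. Its partial compositions are the maps $T^j$ and $h\circ T^j$, which are uniformly Hölder on leaves. By Lemma 2.1, the $k$-th leafwise derivative of $h$ at $\hat y$ is at most $C_{k,\varepsilon}e^{\varepsilon n}$.

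Fix a small $\delta>0$. By transitivity there is $N$ such that the points whose $T$-orbit lies over $U''$ at some time $0\le j\le N$ are $\delta$-dense in $\hat M$.

Given $\hat x$ and $n$, choose such a point $\hat z$, with its time $j$, within $\delta$ of $T^n\hat x$. Intersect the local $T$-stable set of $\hat z$ with the local $T$-unstable set of $T^n\hat x$, and apply $T^{-n}$. We obtain a point $\hat x_n$ exponentially close to $\hat x$. For large $n$, the map $T^{n+j}$ sends the whole local leaf of $\hat x_n$ over $U'$.

Parametrize the local leaves of $\hat x_n$ and $\hat x$ as graphs $\gamma_n$ and $\gamma$ over the same disc. Then $h\gamma_n\to h\gamma$ exponentially fast in $C^0$, and $\|h\gamma_n\|_{C^k}\le C_{k,\varepsilon}e^{\varepsilon n}$. Lemma 2.2 shows that $h\gamma$ is $C^\infty$, uniformly in $\hat x$. ∎

### 3.4. Conclusion

*Proof of Theorem A(1).* Let $x$ be given by Lemma 3.2. Near $h(x)$, the tangent spaces of $\mathcal F'_1,\dots,\mathcal F_m'$ span. Near $x$, those of $\mathcal F_1,\dots,\mathcal F_m$ have zero intersection, by nondegeneracy. So Proposition 3.1 applies to $h^{-1}$, which is therefore $C^\infty$ on an open set.

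The image of this set is open, so by Sard's theorem it contains a regular value. Hence $h$ is also $C^\infty$ on an open set. Apply Proposition 3.3 to $h$ and to $h^{-1}$. ∎

*Proof of Theorem A(2).* Nondegeneracy is an open condition on $E^s_x$ and finitely many unstable spaces. By the cone criterion, these spaces are determined to any given accuracy by finite orbit segments. This gives $C^1$-openness.

For density, choose a preperiodic point $x$ that is not periodic, and put $m=su$. For large $n$, choose $y_0,\dots,y_m\in f^{-n}(x)$ with distinct images $f(y_i)$. Since $x$ is not periodic, no $y_i$ belongs to the finite set $O=\{f^jy_k:j\ge1,\ 0\le k\le m\}$.

Choose a neighbourhood $V$ of $\{y_0,\dots,y_m\}$ that is disjoint from $O$ and on which $f$ is injective. Every point has a preimage outside $V$. So each $y_i$ has a past $\hat y_i$ whose earlier points all avoid $V$.

Perturb $f$ inside $V$, keeping the points $f(y_i)$ unchanged. The chosen orbits persist, and $E^s_x$ and $E^u(\hat y_i)$ do not change. The derivatives at the $y_i$ can be varied independently by $C^\infty$-small perturbations. So the $m+1$ corresponding unstable spaces at $x$ can be made affinely independent in the $m$-dimensional affine space of complements of $E^s_x$. Then $x$ is nondegenerate. ∎

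## 4. Special toral maps

From now on $f$ is a $C^{1+\alpha}$ Anosov map of $\mathbb T^d$. The maps $H^{\pm1}$ are uniformly Hölder at bounded scales. For $v\in\mathbb R^d$ and $m\in\mathbb Z^d$, put
$$x\oplus v=H^{-1}(Hx+v),\qquad c_m(x)=H(x+m)-H(x)-m.$$
Then $F(x\oplus v)=Fx\oplus Av$, and $W^{s}(x)=x\oplus L^{s}$, $W^{u}(x)=x\oplus L^{u}$.

The $c_m$ are uniformly bounded, and $A^nc_m=c_{A^nm}\circ F^n$. As in [AGGS], it follows that $c_m$ takes values in $L^s$, and that $c_m\to0$ uniformly over $m\in A^n\mathbb Z^d$ as $n\to\infty$.

Consider the compact group $X=\varprojlim\mathbb R^d/A^n\mathbb Z^d$, in which $\mathbb R^d$ has dense image. The maps $F^{-n}:\mathbb R^d/A^n\mathbb Z^d\to\mathbb T^d$ identify $X$ with the space of pasts of $f$, and the shift is induced by $F$. By the estimate on $c_m$, the maps $H^{\pm1}-\mathrm{id}$ extend continuously to $X$. Hence $c_m$ and $\oplus$ extend too.

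The action $\oplus$ on $X$ is conjugate by $H$ to the translation action. So both $\oplus$ and $F$ preserve the fully supported probability measure $\mathfrak m=H_*^{-1}(\text{Haar})$.

If an $A$-invariant subspace $L$ is dense in $\mathbb T^d$, then all its orbits in $X$ are dense, because $L+A^n\mathbb Z^d=A^n(L+\mathbb Z^d)$. This applies to every nonzero invariant subspace when $A$ is irreducible. It always applies to $L^u$, since otherwise $A$ would induce on a quotient torus a map with $0<|\det|<1$.

**Lemma 4.1.** *Let $L$ be an invariant subspace that is dense in $\mathbb T^d$. If each $c_m$ is constant on the sets $x\oplus L$, then $H$ descends to $\mathbb T^d$. In particular, $H$ descends if $f$ is special.*

*Proof.* Each $c_m$ is constant on $X$. So $m\mapsto c_m$ is a bounded homomorphism, and it vanishes. If $f$ is special, then $W^u$ is $\mathbb Z^d$-periodic. So $c_m(y)-c_m(x)\in L^u\cap L^s=0$ for $y\in W^u(x)$. ∎

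For the rest of this section, $f$ is special and $A$ is totally non-invertible. The next lemma is known [AGGS, GL], and we include a short proof.

**Lemma 4.2.** *The lattice $A^{-n}\mathbb Z^d$ is $C2^{-n/d}$-dense in $\mathbb R^d$.*

*Proof.* Let $k=(A^T)^nk_0$ be a nonzero vector of the dual lattice. Let $V$ be the $A^T$-cyclic subspace that it generates, and put $e=\dim V$. This subspace is rational, so $|\det A^T|_V|\ge2$.

The multivector $k\wedge A^Tk\wedge\dots\wedge(A^T)^{e-1}k$ is $(\det A^T|_V)^n$ times a nonzero integer multivector. Hence $C|k|^e\ge2^n$. By the transference theorem of the geometry of numbers, the covering radius of a lattice is at most $C_d$ divided by the length of its shortest nonzero dual vector. ∎

Since $H$ descends, we have
$$F^n(x\oplus v)=F^nx+A^nv\qquad(v\in A^{-n}\mathbb Z^d).\tag{4.1}$$

**Proposition 4.3.** *If $f$ is $C^\infty$, then $H^s$ is $C^\infty$.*

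*Proof.* Let $v\in A^{-n}\mathbb Z^d$. By (4.1), the map $x\mapsto x\oplus v$ is the composition of $F^n$, an integer translation and $F^{-n}$. The partial compositions are $F^j$ and $x\mapsto F^jx\oplus A^jv$, which are uniformly Hölder on stable leaves. By Lemma 2.1, the stable derivatives of $x\mapsto x\oplus v$ of order $k$ are at most $C_{k,\varepsilon}e^{\varepsilon n}$.

Write $H^{-1}=\mathrm{id}+\psi$, where $\psi$ is periodic and Hölder. Let $H_n(x)$ be the average of
$$(x\oplus v)-v=Hx+\psi(Hx+v)$$
over $v\in A^{-n}\mathbb Z^d/\mathbb Z^d$. The average of $\psi(\cdot+v)$ is uniformly Hölder and invariant under $A^{-n}\mathbb Z^d$. By Lemma 4.2 it converges exponentially fast to $\int\psi$.

So $H_n\to H+\int\psi$ exponentially fast. By Lemma 2.2, $H$ is uniformly $C^\infty$ along stable leaves. The component $H^s$ is constant along unstable leaves, so Journé's lemma applies. ∎

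We need three results on linear cocycles. Let $B$ be an $\alpha$-Hölder automorphism of an $\alpha$-Hölder vector bundle over the transitive hyperbolic homeomorphism $(X,F)$.

* **(K)** (Kalinin [K].) If all periodic exponents of $B$ are at most $\chi$, then $\|B^n\|\le C_\varepsilon e^{n(\chi+\varepsilon)}$ for all $n\ge0$ and $\varepsilon>0$.
* **(DG)** (DeWitt and Gogolev [DG].) If all periodic points have the same exponents, then $B$ has a dominated splitting at every gap between these exponents.
* **(BG)** (Bochi and Garibaldi [BG].) Suppose that $\|B^n\|\le C_\varepsilon\mu^ne^{\varepsilon|n|}$ for all $n\in\mathbb Z$ and $\varepsilon>0$, and that $B$ has no proper nonzero $\alpha$-Hölder invariant subbundle. Then $\|B^n\|\le C\mu^n$ for all $n\in\mathbb Z$.

The first two pass from subshifts of finite type to $X$ through a Markov partition. For (DG) one uses that domination is equivalent to a uniform exponential gap between singular values [BGo]. The third is the existence of extremal norms for irreducible strongly bunched automorphisms, applied to $B$ and to $B^{-1}$.

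**Proposition 4.4.** *Condition (b) holds.*

*Proof.* Fix $t<0$. For a periodic point $p$ with stable exponents $\chi_j(p)$, put
$$\Psi(p)=\sum_j\max(\chi_j(p)-t,0),\qquad\Psi^*=\sup_p\Psi(p).$$
As $t$ varies, the numbers $\Psi(p)$ determine the exponents of $p$. So it suffices to prove that $\Psi(p)=\Psi^*$.

Let $\sigma_j$ be the singular values of $Df^n|E^s_z$, and put $\varphi_n(z)=\prod_j\max(1,e^{-nt}\sigma_j)$. This is the norm at time $n$ of the cocycle $\bigoplus_{j\ge0}e^{-jt}\bigwedge^jDf|E^s$. By (K), $\varphi_n\le C_\varepsilon e^{n(\Psi^*+\varepsilon)}$ for every $\varepsilon>0$. The image of the unit ball under $Df^n|E^s_z$ can be covered by $C_d\varphi_n(z)$ balls of radius $e^{nt}/2$.

Fix periodic points $p,q$ and $\varepsilon>0$. Choose a large common period $N$, and then a small $r_0$. For $r\le r_0$, every set $f^NB^s(z,r)$ can be covered by at most $e^{N(\Psi^*+\varepsilon)}$ stable balls of radius $e^{Nt}r$. For $z$ in a neighbourhood of $p$, which does not depend on $r_0$, at most $e^{N(\Psi(p)+\varepsilon)}$ balls are needed.

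**Upper bound.** Let $n$ be a large multiple of $N$. By Lemma 4.2 there is $v\in A^{-n}\mathbb Z^d$ such that $y=q\oplus v$ is within $Ce^{-cn}$ of $p$. So for large $n$ the orbit of $y$ follows that of $p$ arbitrarily closely for $\eta n$ steps. The constant $\eta\in(0,1)$ does not depend on $p$, $q$ or $\varepsilon$.

The maps $x\mapsto x\oplus v$ are equicontinuous. So there is $\rho>0$, independent of $n$, with $B^s(q,\rho)\oplus v\subset B^s(y,r_0)$. By (4.1),
$$f^nB^s(q,\rho)\subset f^nB^s(y,r_0).$$
Iterate the covering estimate along the orbit of $y$, keeping at each stage only the balls that meet the current image of $B^s(y,r_0)$. We find that $f^nB^s(q,\rho)$ can be covered by at most
$$Ce^{n(\eta\Psi(p)+(1-\eta)\Psi^*+\varepsilon)}$$
balls of radius $r_0e^{nt}$.

**Lower bound.** Let $k$ be the number of stable exponents of $q$ that exceed $t$. The Hadamard–Perron theorem [KH, Theorem 6.2.8], applied to $f^N|W^s(q)$, gives a locally invariant $C^1$ disc $D$ of dimension $k$ tangent to the corresponding subspace. Since $f^N$ contracts the leaf, we may take $D\subset B^s(q,\rho)$ small and forward invariant.

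The set $f^nD\subset D$ has $k$-volume at least $ce^{n(\Psi(q)+kt-\varepsilon)}$. A ball of radius $r$ meets $D$ in volume $O(r^k)$. So any covering as above needs at least $c'e^{n(\Psi(q)-\varepsilon)}$ balls.

Letting $n\to\infty$ and then $\varepsilon\to0$ gives
$$\Psi(q)\le\eta\Psi(p)+(1-\eta)\Psi^*.$$
Taking the supremum over $q$ gives $\Psi^*\le\Psi(p)$. ∎

## 5. Constant exponents imply smoothness

To finish the proof of Theorem B, we assume (b) and prove (c) in each of two cases:

* **(S)** $f$ is special and $A$ is totally non-invertible;
* **(I)** $A$ is irreducible.

Let $\log\mu_1<\dots<\log\mu_l$ be the distinct stable exponents. By (DG) there is a dominated splitting $E^s=E_1\oplus\dots\oplus E_l$ over $X$, which is Hölder because it is dominated. By (K),
$$\|DF^n|E_i\|\le C_\varepsilon\mu_i^ne^{\varepsilon|n|}\qquad(n\in\mathbb Z).\tag{5.1}$$
Decrease $\alpha$ so that all these bundles and cocycles are $\alpha$-Hölder.

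The bundle $E_{\le i}=E_1\oplus\dots\oplus E_i$ is characterized by forward growth, so it is defined on $\mathbb T^d$. It is tangent to a $\mathbb Z^d$-periodic strong stable foliation $W_i$ of $\mathbb R^d$. Let $W_0$ be the foliation by points.

We show by downward induction that $H$ maps each $W_i$ to a linear foliation. This holds for $W_l=W^s$. Fix $i\geq1$, and assume that
$$W_i(x)=x\oplus L\quad\text{for all }x,$$
where $L\subset L^s$ is $A$-invariant. Write $\mu=\mu_i$. The leaf distance from $x$ to $x\oplus v$ is uniformly bounded for bounded $v\in L$. Indeed, $H^{-1}$ is uniformly continuous, and a path of small diameter in a leaf stays in one plaque.

### Step 1. The spectral radius of $A|L$ is at most $\mu$

Otherwise there are $v\in L\setminus\{0\}$ and $\lambda>\mu$ with $|A^{-n}v|\le C\lambda^{-n}$. Cut the path $t\mapsto x\oplus tv$, $0\le t\le1$, into about $\lambda^{-n}$ equal pieces. The endpoints of each piece are the $F^n$-images of two points at bounded leaf distance. By (5.1),
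$$|(x\oplus v)-x|\le C_\varepsilon\lambda^{-n}\mu^ne^{\varepsilon n}\to0 .$$
This contradicts $v\neq0$.

### Step 2. Affine coordinates

Let $\mathcal E_x$ be the orthogonal complement of $E_{\le i-1}(x)$ in $E_{\le i}(x)$, and let $q_x:\mathbb R^d\to\mathcal E_x$ be the orthogonal projection. The cocycle $B^n_x=q_{F^nx}DF^n_x|\mathcal E_x$ is isomorphic to $DF|E_i$, so it satisfies (5.1). On $E_{\le i}(x)$ we have $q_{F^nx}DF_x^n=B^n_xq_x$.

For $y\in W_i(x)$, define
$$\Pi_{xy}=\lim_{n\to\infty}(B_x^n)^{-1}q_{F^nx}B^n_y,\qquad\theta_x(y)=\lim_{n\to\infty}(B^n_x)^{-1}q_{F^nx}(F^ny-F^nx).$$

Consecutive terms of the first sequence differ by $O(e^{2\varepsilon n}|F^nx-F^ny|^\alpha)$. Its limit $\Pi_{xy}:\mathcal E_y\to\mathcal E_x$ is the usual stable holonomy. The same estimate shows that
$$\Pi_{xy}\Pi_{yz}=\Pi_{xz},\qquad B_x\Pi_{xy}=\Pi_{Fx,Fy}B_y,$$
and that $\Pi$ preserves every Hölder $B$-invariant subbundle over $X$.

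The $n$-th term of the second sequence vanishes at $y=x$. Its leafwise derivative at $y$ is
$$(B^n_x)^{-1}q_{F^nx}DF^n_y=(B_x^n)^{-1}q_{F^nx}B_y^nq_y+O\big(e^{2\varepsilon n}|F^nx-F^ny|^\alpha\big).$$
So both sequences converge exponentially fast, uniformly at bounded leaf distance. The limit $\theta_x:W_i(x)\to\mathcal E_x$ is a $C^1$ submersion, with
$$D_y\theta_x=\Pi_{xy}q_y,\qquad\ker D_y\theta_x=E_{\le i-1}(y).\tag{5.2}$$
By definition, $\theta_{Fx}(Fy)=B_x\theta_x(y)$. Comparing derivatives gives $\theta_x(z)=\theta_x(y)+\Pi_{xy}\theta_y(z)$.

For $v\in L$, put $\xi_v(x)=\theta_x(x\oplus v)$. By uniform convergence, $\xi_v(x)$ and $\Pi_{x,x\oplus v}$ extend continuously to $(x,v)\in X\times L$. On sections of $\mathcal E$ over $X$, define
$$U_v\eta(x)=\Pi_{x,x\oplus v}\,\eta(x\oplus v),\qquad\mathcal T\eta(x)=B_x^{-1}\eta(Fx).$$
Then $U$ is a representation of $L$, and
$$\xi_{v+w}=\xi_v+U_v\xi_w,\qquad\xi_v=\mathcal T\xi_{Av},\qquad U_v\mathcal T=\mathcal TU_{Av}.\tag{5.3}$$

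### Step 3. A criterion for linearity

Let $\mathcal G\subset\mathcal E$ be a Hölder invariant subbundle over $X$. The identities (5.3) pass to $\mathcal E/\mathcal G$. Call $\mathcal G$ *good* if every linear combination of the sections $\xi_v \bmod\mathcal G$ that vanishes at one point vanishes identically.

*If $\mathcal G$ is good, then $v\mapsto\xi_v\bmod\mathcal G$ is linear.*

To see this, work modulo $\mathcal G$. The span of the $\xi_v$ embeds in a fibre, so it is finite-dimensional. By (5.3), the maps $\eta\mapsto U_v\eta+\xi_v$ define a continuous homomorphism from $L$ to the affine group of this span. Such a homomorphism is smooth. So $\xi_v=\ell(v)+O(|v|^2)$ near $0$, with $\ell$ linear. By Step 1,
$$\xi_v=\mathcal T^n\xi_{A^nv}=\mathcal T^n\ell(A^nv)+O(\mu^ne^{3\varepsilon n}).$$
Thus $v\mapsto \xi_v$ is a pointwise limit of linear maps, and so it is linear.

### Step 4. In case (S), the zero subbundle is good

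In this case the sections $\xi_v$ are defined on $\mathbb T^d$. If $f^nx=f^ny$, then for all $v$,
$$B^n_x\xi_v(x)=\xi_{A^nv}(f^nx)=B^n_y\xi_v(y).$$
So a linear combination that vanishes at $x$ vanishes at every such $y$. These points are dense, by (4.1) and Lemma 4.2.

### Step 5. In case (I), the zero subbundle is good

Take a maximal flag $0=\mathcal E^0\subsetneq\dots\subsetneq\mathcal E^k=\mathcal E$ of $\alpha$-Hölder invariant subbundles over $X$. The bundle $\mathcal E^k$ is trivially good. We assume that $\mathcal E^j$ is good and prove that $\mathcal E^{j-1}$ is good.

Put $\bar\xi_v=\xi_v\bmod\mathcal E^{j-1}$ and $\mathcal Q=\mathcal E^j/\mathcal E^{j-1}$. Let $V\subset L$ be the kernel of the linear map $v\mapsto\xi_v\bmod\mathcal E^j$. It is $A$-invariant, and $\bar\xi_w$ is a section of $\mathcal Q$ for $w\in V$. By (BG), $\|B^n|\mathcal Q\|\le C\mu^n$ for all $n\in\mathbb Z$. Hence on $\mathcal Q$,
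$$\|\mathcal T^n\|\le C\mu^{-n}\quad(n\in\mathbb Z),\qquad\|\Pi_{xy}\|\le C.\tag{5.4}$$

**$A|V$ has an eigenvalue of modulus $\mu$.** Suppose not. By Step 1 there is $\nu<\mu$ with $\|A^n|V\|\le C\nu^n$ for $n\geq0$. Then (5.3) and (5.4) give $\|\bar\xi_w\|_\infty\le C\mu^{-n}$ for $w\in V$ with $|w|\le\nu^{-n}$. So
$$\sup\{\|\bar\xi_w\|_\infty:w\in V,\ |w|\le R\}=o(R).\tag{5.5}$$

Fix $x\in\mathbb R^d$ and $e\in\mathcal E^j_x\setminus\mathcal E_x^{j-1}$. For $y\in W_i(x)$, let $Y(y)$ be the shortest vector in $\Pi_{yx}e+\mathcal E^{j-1}_y$. This is a continuous vector field on the leaf, and it is bounded by (5.4). Let $y(R)$ be an integral curve starting at $x$, given by Peano's theorem. By (5.2),
$$\theta_x(y(R))\in Re+\mathcal E^{j-1}_x .$$
Write $y(R)=x\oplus w$. Since $\mathcal E^j$ is good, $w\in V$. Since $H-\mathrm{id}$ is bounded, $|w|\le CR+C$. This contradicts (5.5).

An irreducible matrix is semisimple. So there is a nonzero invariant subspace $V_0\subset V$ on which $|A^nw|$ is comparable to $\mu^n|w|$, uniformly in $n\in\mathbb Z$. Choosing $n$ with $|A^nw|$ of order one, we get $\|\bar\xi_w\|_\infty\le C|w|$ for $w\in V_0$.

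**All the sections $\bar\xi_v$ are invariant under $V_0$.** We work in the Hilbert space $L^2(X,\mathfrak m;\mathcal Q)$. By (5.4) and the invariance of $\mathfrak m$, the representation $U$ is uniformly bounded and strongly continuous there, and $\|\mathcal T^n\|\le C\mu^{-n}$.

For $w\in V_0$ we have $\bar\xi_{(t+t')w}-\bar\xi_{tw}=U_{tw}\bar\xi_{t'w}$. So $t\mapsto\bar\xi_{tw}$ is a Lipschitz curve in a Hilbert space. It is therefore differentiable at some $t$, and by the same identity it is differentiable at $0$. Expanding $w$ in a basis of $V_0$, and using (5.3) and strong continuity, we get
$$\bar\xi_w=\ell(w)+o(|w|)\qquad(w\to0,\ w\in V_0)$$
with $\ell$ linear. Hence, for fixed $w\in V_0$, the sequence $\mu^{-n}\bar\xi_{A^nw}$, $n\ge0$, is relatively compact.

For every $v\in L$ we have $A^nv\to0$, and so
$$\|(U_v-1)\bar\xi_w\|_2=\|\mathcal T^n(U_{A^nv}-1)\bar\xi_{A^nw}\|_2\le C\big\|(U_{A^nv}-1)\mu^{-n}\bar\xi_{A^nw}\big\|_2\to0 .$$
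Thus the continuous section $(U_v-1)\bar\xi_w$ is zero. The first identity in (5.3) gives $(U_w-1)\bar\xi_v=(U_v-1)\bar\xi_w$. Hence $U_w\bar\xi_v=\bar\xi_v$ for all $v\in L$ and $w\in V_0$.

A linear combination of the $\bar\xi_v$ that vanishes at $x$ therefore vanishes on $x\oplus V_0$, which is dense in $X$. So $\mathcal E^{j-1}$ is good.

### Step 6. Closing the induction

In both cases, Step 3 now gives
$$\theta_x(x\oplus v)=C_xv\qquad(v\in L),\tag{5.6}$$
with $C_x:L\to\mathcal E_x$ linear. The map $C_x$ is onto, because $\theta_x$ is a submersion. Its kernel $L'$ does not depend on $x$, because the zero subbundle is good, and it is $A$-invariant by (5.3).

The identity $\xi_v=\mathcal T^n\xi_{A^nv}$ shows that $L'$ contains all generalized eigenspaces of $A|L$ of modulus less than $\mu$. With Step 1, all eigenvalues of $A$ on $L/L'$ have modulus $\mu$.

The set $\theta_x^{-1}(0)=x\oplus L'$ is connected. By (5.2) it is a submanifold tangent to $E_{\le i-1}$. So it equals $W_{i-1}(x)$, and the induction is complete.

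It follows that $L^s=L_1\oplus\dots\oplus L_l$, where $L_i$ is the sum of the generalized eigenspaces of modulus $\mu_i$, and that $W_i(x)=x\oplus(L_1+\dots+L_i)$.

### Step 7. Proof of (c)

**$H$ descends.** Only case (I) needs a proof. Take $i=1$ in (5.6). Then $C_x$ is invertible, and $Hy-Hx=C_x^{-1}\theta_x(y)$ on $W_1(x)$. By construction, $\theta_{x+m}(y+m)=\theta_x(y)$ for $m\in\mathbb Z^d$. Therefore
$$c_m(y)-c_m(x)=(C_{x+m}^{-1}-C_x^{-1})\,\theta_x(y)\qquad(y\in W_1(x)).$$
The left side is bounded and $\theta_x$ is onto, so both sides vanish. Lemma 4.1 applies with $L=L_1$.

**$H^s$ is $C^{1+\beta}$.** Fix $i$, and let $H_i$ be the $L_i$-component of $H$. By (5.6), $H_i-H_i(x)=(C_x|L_i)^{-1}\theta_x$ on $W_i(x)$.

Put $E^c=E_{i+1}\oplus\dots\oplus E_l\oplus E^u$. For some $\nu\in(\mu_i,1)$ we have $\|DF^{-n}|E^c\|\le C\nu^{-n}$. If $y$ and $z$ are joined by a curve tangent to $E^c$, then $|A^{-n}(Hy-Hz)|=O(\nu^{-n})$. This forces $H_i(y)=H_i(z)$.

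Every $y$ near $x$ is joined to a point $z$ of the local leaf $W_i(x)$ by such a curve, of length $O(|y-x|)$. Indeed, write the local leaf as the zero set of a $C^1$ submersion $p$. By Peano's theorem, lift the segment from $p(y)$ to $0$ to a curve tangent to $E^c$.

Let $\mathrm{pr}_x$ be the projection onto $E_{\le i}(x)$ along $E^c(x)$. By continuity of the bundles, $z-x=\mathrm{pr}_x(y-x)+o(|y-x|)$. So $H_i$ is differentiable at $x$, with
$$D_xH_i=(C_x|L_i)^{-1}\,q_x\,\mathrm{pr}_x .$$

The map $x\mapsto C_xv=\xi_v(x)$ is Hölder. Indeed, its approximants converge exponentially fast, and their Hölder constants grow at most exponentially. Hence $H_i$ is $C^{1+\beta}$ for some $\beta>0$.

Finally, $DH_i$ maps $E_i$ isomorphically onto $L_i$ and vanishes on the other $E_j$. So $DH^s|E^s$ is an isomorphism. This proves (c). Together with Propositions 4.3 and 4.4, it proves Theorem B. ∎

## 6. The hypotheses are needed

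**Nondegeneracy in Theorem A.** Let $F=A+\phi$, where $\phi$ is small, periodic and $L^u$-valued. The induced map is special, so it is conjugate to $A$. But $\phi$ can be chosen to change the unstable Jacobian at a fixed point, and then the conjugacy is not a diffeomorphism.

**Total non-invertibility in Theorem B(1).** Suppose that $A$ has a unit eigenvalue. Split $\mathbb R^d=V_1\oplus V_2$ rationally into the unit and non-unit parts, and let $\Gamma$ be the projection of $\mathbb Z^d$ to $V_1$. Then $A$ induces an Anosov automorphism of $V_1/\Gamma$. Let $F_1$ lift a small perturbation of it that is supported very near $0$ and changes the stable exponents at $0$. The map $F_1\times A|V_2$ descends to a special Anosov map of $\mathbb T^d$ that violates (b).

**Irreducibility in Theorem B(2).** Let $A_0$ be a hyperbolic automorphism of $\mathbb T^2$ with $A_0e=\lambda e$ and $0<\lambda<1$. The map
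$$f(x,y)=(2x,\ A_0y+\varepsilon\sin(2\pi x)\,e)$$
of $\mathbb T^3$ satisfies (b). Its unstable space along a past contains the vector $(1,\sigma e)$, where
$$\sigma=\pi\varepsilon\sum_{n\ge1}(\lambda/2)^{n-1}\cos2\pi x_{-n}.$$
At $x=0$, the sign of $\sigma$ depends on the choice of $x_{-1}\in\{0,\tfrac12\}$. So $f$ is not special.
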